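\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Birational cancellation]{Birational cancellation and conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every conic bundle with sufficiently large nodal discriminant
remains irrational after multiplication by any variety of a given
dimension, and satisfies birational cancellation in that dimension.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec.intro}
Let $k$ be a field of characteristic zero and $X$ a variety over $k$;
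varieties are geometrically integral.
Zariski's cancellation problem asks whether the birational type of
$X\times\PP^m$ determines that of $X$.
The first counterexamples were conic bundles over rational surfaces.
The threefolds of Beauville, Colliot-Th\'el\`ene, Sansuc and
Swinnerton-Dyer \cite{BCSS} are irrational, and their products with $\PP^2$
are rational \cite{SB}.
Recently Tschinkel and Zhang found stably rational smooth cubic threefolds
\cite{TZ}.

For a conic bundle $X\to S$ with discriminant $\Delta$ there are two kinds of
irrationality theorems.
The first kind applies to every member of a family, but concerns $X$ itself.
Sarkisov proved that $X$ is irrational when $4K_S+\Delta$ is effective
\cite{sarkisov}.
Cavenaghi, Katzarkov, Pomerleano and Zhang used quantum cohomology to replace
$4$ by $2$, as conjectured by Shokurov \cite{CKPZ}.
For smooth cubic threefolds, Gong and Xu also obtain the irrationality of
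$X\times\PP^1$ \cite{GX}.
The second kind applies to all the products $X\times\PP^m$, but only for very
general $X$.
Such results are due to Hassett, Kresch and Tschinkel \cite{HKT}, and for
cubic threefolds to Engel, de Gaay Fortman and Schreieder \cite{EGFS}.
The invariant of Artin and Mumford \cite{AM} has neither restriction, but it
vanishes for standard conic bundles over rational complex surfaces with
connected discriminant.

We prove a theorem that holds for every member of a family and for any
prescribed $m$.
The main result is:

\begin{theo}
\label{thm.main}
For every integer $m\ge 0$ there is a positive integer $q=q(m)$ with the
following property.
Let $X\to S$ be a conic bundle over a smooth projective surface over $k$,
whose Brauer class has a nodal ramification curve $\Delta$.
Assume that $qK_S+\Delta$ is pseudo-effective. Then:
\begin{itemize}
\item[(i)] $X\times Z$ is irrational for every variety $Z$ of dimension at
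most $m$.
\item[(ii)] If $X\times\PP^m$ is birational to $X'\times\PP^m$, then $X$ is
birational to $X'$.
\item[(iii)] Every birational automorphism of $X\times\PP^m$ descends to $S$.
\end{itemize}
\end{theo}

For example, Theorem \ref{thm.main} applies to \emph{all} conic bundles over
$\PP^2$ ramified along a smooth curve of degree at least $3q$.
This includes any that are unirational, retract rational, or have a Chow
decomposition of the diagonal.

The theorem follows from a rigidity statement for arbitrary rationally
connected fibrations.
Recall that a fiber is \emph{split} if it has a geometrically irreducible
component of multiplicity one \cite{skorobogatov}.

\begin{theo}
\label{thm.general}
For every $n$ there is a rational number $\gamma=\gamma(n)>0$ with the
following property.
Let $\pi\colon X\to S$ be a surjective morphism of smooth projective
varieties over $k$, with $\dim X\le n$ and rationally connected geometric
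generic fiber.
Let $\Delta\subset S$ be a reduced normal crossing divisor, such that the
fibers of $\pi$ over the generic points of $\Delta$ are not split.
Assume that $K_S+\gamma\Delta$ is pseudo-effective.
Then $\pi$ factors rationally through every dominant rational map
$X\dashrightarrow T$ whose generic fiber is birational to a Fano variety with
canonical singularities.
\end{theo}

In particular, every Mori fiber space birational to $X$ is fibered over $S$,
and $X$ is irrational if $\dim S>0$.
No boundedness of the fibers of $\pi$ is assumed.
The deduction of Theorem \ref{thm.main} works over a base of any fixed
dimension.
For instance, (i)--(iii) hold for conic bundle surfaces over $\PP^1_k$ whose
ramification divisor has degree at least a constant depending only on $m$,
whatever the Galois action on the Picard group.

We do not prove stable irrationality for every member of a family: our
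constant $q$ depends on $m$, and we do not compute it.
Theorem \ref{thm.main} does give a dichotomy.
Either all conic bundles over $\PP^2$ with nodal ramification curve of
sufficiently large degree are stably irrational, or there are stably rational
threefolds $X$ for which the least $m$ making $X\times\PP^m$ rational is
arbitrarily large.

The proof joins two fibrations by a path in the boundary of the
pseudo-effective cone, as in the proof of the Sarkisov program by Hacon and
McKernan \cite{HM}.
Each step of the path is controlled by Birkar's boundedness theorems.
Blanc, Lamy and Zimmermann used boundedness of Fano varieties in a related
way, to control relations among Sarkisov links \cite{BLZ}.
The use of a ramification divisor as a boundary on all birational models at
once comes from the minimal model program for orders and Brauer classes
\cite{bMMP}.
What we add is an induction on the dimension of intermediate fields, in which
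the non-split divisors are carried along with a coefficient that decreases at
each stage.

\section{Background}
\label{sec.background}

\subsection{Split valuations}
\label{ss.split}
We fix $\pi\colon X\to S$ as in Theorem \ref{thm.general}.
Let $K=k(S)$, let $V$ be the generic fiber of $\pi$, and let $U\subset S$ be
a dense open subset over which $\pi$ is smooth with geometrically integral
fibers.
Throughout, $L$ denotes an intermediate field
\[ K\subset L\subset k(X). \]
If $L\ne K$, then $L$ is the function field of a positive-dimensional,
geometrically rationally connected variety over $K$.

We call an extension of discretely valued fields \emph{regular} if it has
ramification index one and the smaller residue field is algebraically closed
in the larger.
A discrete valuation $v$ of $L$, trivial on $k$, is \emph{split} if there is
a regular extension $(L,v)\subset (L',v')$ with $V(L')\ne\emptyset$.

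\begin{prop}
\label{prop.split}
Let $v$ be a discrete valuation of $L$, trivial on $k$.
\begin{itemize}
\item[(i)] If the center of $v$ on $S$ lies in $U$, or if $L=k(X)$, then $v$
is split.
\item[(ii)] If $v$ is split and $(L_1,v_1)\subset(L,v)$ is a regular extension
with $K\subset L_1$, then $v_1$ is split.
\item[(iii)] The valuation of $K$ given by a prime divisor $D\subset S$ is
split if and only if the fiber of $\pi$ over the generic point of $D$ is
split.
\end{itemize}
\end{prop}

\begin{proof}
If $v$ is centered in $U$, then $V_L$ has a smooth model with geometrically
integral special fiber over the valuation ring.
This fiber defines a regular extension $L\subset L(V)$.
If $L=k(X)$ we take $L'=L$.
This proves (i).
Assertion (ii) holds because regular extensions can be composed.

A geometrically irreducible component of multiplicity one over $D$ defines a
regular extension $K\subset k(X)$.
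Conversely, suppose that $V$ has a point over a regular extension $(L',v')$.
By properness it specializes to a point $x$ of the fiber.
A local equation of $D$ has $v'$-value one, so it does not lie in
$\mathfrak{m}_x^2$.
Hence the fiber is regular at $x$.
The component through $x$ has multiplicity one, and its field of constants
embeds in the residue field of $v'$.
So this component is geometrically irreducible.
\end{proof}

Let $k\subset L_0\subset L$ be a subfield, algebraically closed in $L$.
It need not contain $K$.
A \emph{model} of $L/L_0$ is a normal projective variety $F$ over $L_0$ with
function field $L$.
We let $\Delta_F$ be the sum of the prime divisors of $F$ whose valuations are
not split.
This sum is finite by Proposition \ref{prop.split}(i).
Its formation commutes with pushforward under birational contractions, and
with restriction to generic fibers.

\subsection{Minimal models}
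\label{ss.mmp}
We write $a(E,F,B)$ for the log discrepancy of a divisor $E$ over a pair
$(F,B)$.
The pair is $\varepsilon$-lc if all log discrepancies are at least
$\varepsilon$.
A \emph{contraction} is a projective morphism $f$ of normal varieties with
$f_*\mathcal{O}=\mathcal{O}$.

We use the results of \cite{BCHM} over fields of characteristic zero;
see \cite{LM} for general ground fields.
When $k$ is algebraically closed, the other fields that occur are function
fields over $k$, and the relative statements of \cite{BCHM} suffice.
Besides the existence of Mori fiber spaces, and of good minimal models for klt
pairs with big boundary, we need the following.
\begin{itemize}
\item[(M1)] A klt pair has finitely many exceptional divisors of log
discrepancy at most $1$.
Any set of them is the set of exceptional divisors of a projective birational
morphism from a $\Q$-factorial variety \cite[Cor.~1.4.3]{BCHM}.
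\item[(M2)] Let $(F,B)$ be projective, $\Q$-factorial and klt, with $B$ big
and $K_F+B\sim_\Q0$.
Then $F$ is a Mori dream space \cite[Cor.~1.3.2]{BCHM}.
In particular, every effective divisor on $F$ has a good minimal model.
\item[(M3)] Let $Y$ be smooth and projective, $A_*$ a general ample
$\Q$-divisor, and $\mathcal{C}$ a rational polytope of klt boundaries
$\Theta\ge A_*$.
The set of $\Theta\in\mathcal{C}$ with $K_Y+\Theta$ pseudo-effective is a
finite union of closed rational polytopes $\mathcal{W}_i$.
For each $i$ there is a birational contraction $Y\dashrightarrow Y_i$ that is
a weak log canonical model of $(Y,\Theta)$ for all $\Theta\in\mathcal{W}_i$.
For these $\Theta$ the pushforward of $K_Y+\Theta$ to $Y_i$ is semiample
\cite[Cors.~1.1.5, 3.9.2]{BCHM}.
\end{itemize}
Log discrepancies do not decrease on passing to a weak log canonical model.
If $K_F+B\sim_\Q 0$, they are unchanged by any birational contraction.

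\subsection{Boundedness}
\label{ss.bounded}
We use three theorems of Birkar.
Their hypotheses and conclusions may be checked over an algebraic closure of
the ground field.
All varieties have dimension at most $n$, and $\varepsilon>0$ is fixed.
\begin{itemize}
\item[(B1)] The $\varepsilon$-lc Fano varieties $G$ form a bounded family.
There is $t=t(n,\varepsilon)\in(0,1]$ such that $(G,tD)$ is log canonical for
all such $G$ and all $0\le D\sim_\Q -K_G$ \cite[Thms.~1.1, 1.6]{BAB}.
\item[(B2)] There is $\delta=\delta(n,\varepsilon)>0$ with the following
property.
Let $(F,B)$ be $\varepsilon$-lc and $F\to G$ a contraction, such that
$K_F+B\sim_\Q0$ over $G$ and $-K_F$ is big over $G$.
Then the generalized pair on $G$ given by the canonical bundle formula is
generalized $\delta$-lc \cite[Thm.~1.1]{birkarsing}.
\item[(B3)] Fix $r$.
Consider projective $\varepsilon$-lc pairs $(F,B)$, with a contraction
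$g\colon F\to G$ and a very ample divisor $A$ on $G$, such that
\[ A^{\dim G}\le r,\qquad K_F+B\sim_\Q g^*N,\qquad A-N\text{ is ample}, \]
and $-K_F$ is big over $G$.
Let $D$ be any reduced divisor with $\varepsilon D\le B$.
Then the couples $(F,D)$ form a bounded family
\cite[Thms.~1.2, 1.3]{birkarfib}.
\end{itemize}

\section{Non-split divisors and Fano fibrations}
\label{sec.families}
In this section and the next, $c$ is a rational number with $0<c\le 1/2$.

\begin{defi}
\label{def.model}
A \emph{$c$-model} of $L/L_0$ is a model $F$ together with a $\Q$-divisor
\[ B=c\Delta_F+B', \]
where $B'$ is effective and big, $(F,B)$ is $c$-lc, and $K_F+B\sim_\Q0$.
\end{defi}

The image of a $c$-model under a birational contraction is again a $c$-model.
The next result says that $c$-models also descend to the base of a fibration,
with a uniform loss in $c$.

\begin{prop}
\label{prop.descent}
Given $n$ and $c$, there is a rational number $c'=c'(n,c)\in(0,1/2]$ with the
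following property.
Let $(F,B)$ be a $c$-model of $L/L_0$ with $\dim F\le n$.
Let $f\colon F\to G$ be a contraction with $0<\dim G<\dim F$.
If the field $L_1=L_0(G)$ contains $K$, then $L_1/L_0$ has a $c'$-model.
\end{prop}

\begin{proof}
All bounds below depend only on $n$ and $c$.
By (M1) we may assume that $F$ is $\Q$-factorial.

\smallskip\noindent
\emph{Step 1: a bounded model of $G$.}
Write $B'\sim_\Q f^*A_G+E$, with $A_G$ an ample $\Q$-divisor and $E\ge0$.
For small rational $s>0$ the boundary
\[ B_s=c\Delta_F+(1-s)B'+sE \]
is $c/2$-lc, and $K_F+B_s\sim_\Q -sf^*A_G$.
By (B2) there is a uniform $\delta>0$ such that the induced generalized pair on
$G$ is generalized $2\delta$-lc.
On a sufficiently high resolution, the sum of its moduli part and the pullback
of $sA_G$ is nef and big.
We represent this sum by a general ample $\Q$-divisor plus an arbitrarily small
multiple of a fixed effective divisor, and push forward.
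This gives a big boundary $B_G$ with $(G,B_G)$ $\delta$-lc and
$K_G+B_G\sim_\Q0$.

By (M1) and (M2), the anticanonical model
\[ G'=\Proj\bigoplus_{j\ge0}H^0(G,-jK_G) \]
exists, and $G\dashrightarrow G'$ is a birational contraction.
So $G'$ is a $\delta$-lc Fano variety.
By (B1) there are uniform integers $\ell$ and $r$ such that $A=-\ell K_{G'}$ is
very ample and $A^{\dim G'}\le r$.

\smallskip\noindent
\emph{Step 2: a $c$-model over $G'$.}
Choose a Cartier divisor $W\ge -K_G$ on $G$.
Let $D$ be obtained from $f^*W$ by subtracting the closure of the pullback of
$W+K_G$ over the smooth locus of $G$.
A section of $jD$ has no poles on the generic fiber of $f$, so it is a rational
function on $G$.
Comparing divisors gives
\[ H^0(F,jD)=H^0(G,-jK_G)\qquad (j\ge0). \]
By (M2), $D$ has a good minimal model $F'$, and it comes with a contraction
\[ g\colon F'\to G'. \]
With the pushforward $B_{F'}$ of $B$, this is a $c$-model of $L/L_0$.

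\smallskip\noindent
\emph{Step 3: the degree of $\Delta_{G'}$ is bounded.}
Let $H$ be the pullback of a general member of $|A|$.
The pair $(F',B_{F'}+\frac12H)$ is $c$-lc, and its log canonical divisor is
$\Q$-linearly equivalent to $\frac12g^*A$.
By (B3), the couples $(F',\Delta_{F'}+H)$ are bounded over the algebraic
closure of $L_0$.
Since $H$ is nef and has bounded degree, the Hodge index inequalities bound the
degree of the graph of $g$.
So the data $(F',\Delta_{F'},g)$ form a bounded family.

The generic fiber of $g$ is geometrically integral and is not contained in
$\Delta_{F'}$.
Both conditions on a fiber are constructible in families.
By Noetherian induction on the parameter space, they hold for all fibers of $g$
outside a divisor $\Sigma\subset G'$ of bounded degree.

Let $E_1$ be a prime divisor of $G'$ not contained in $\Sigma$.
The fiber of $g$ over its generic point defines a prime divisor $E$ of $F'$,
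not contained in $\Delta_{F'}$.
The corresponding extension of valued fields is regular.
Since $E$ is split, so is $E_1$, by Proposition \ref{prop.split}(ii).
Thus $\Delta_{G'}\subset\Sigma$.

\smallskip\noindent
\emph{Step 4: the boundary.}
By Step 3 there is a uniform positive integer $e$ and a divisor $D'\in|eA|$
with $D'\ge\Delta_{G'}$.
Containing $\Delta_{G'}$ is a linear condition, so we may take $D'$ defined
over $L_0$.
Let $t=t(n,\delta)$ be as in (B1).
The pair $(G',\frac{t}{e\ell}D')$ is log canonical and $G'$ is $\delta$-lc.
Hence $(G',\frac{t}{2e\ell}D')$ is $\delta/2$-lc.
We add to this boundary a general effective $\Q$-divisor equivalent to
$-(1-\frac t2)K_{G'}$.
The result is a $c'$-model, with
\[ c'=\min\Big(\frac12,\ \frac\delta2,\ \frac{t}{2e\ell}\Big). \qedhere \]
\end{proof}

\section{Construction}
\label{sec.constr}

\subsection{Construction I: A Mori fiber space}
\label{ss.constrI}
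For a divisor $E$ over a model of $L/L_0$, we put $\nu(E)=0$ if $E$ is split
and $\nu(E)=1$ otherwise.

\begin{prop}
\label{prop.mori}
Suppose that $L\ne L_0$ and that $L/L_0$ has a $c$-model.
Then it has a $\Q$-factorial $c$-model $(F,B)$ with a Mori fiber space
structure $F\to G$ for $K_F+c\Delta_F$, such that
\begin{equation}
\label{eqn.terminal}
a(E,F,c\Delta_F)>1-c\,\nu(E)
\end{equation}
for every exceptional divisor $E$ over $F$.
\end{prop}

\begin{proof}
Start with a $\Q$-factorial $c$-model $(F_0,c\Delta_{F_0}+B_0')$.
By (M1) there is a birational morphism $\mu\colon F_1\to F_0$ from a
$\Q$-factorial variety, extracting exactly the exceptional divisors with
\[ a(E,F_0,c\Delta_{F_0})\le 1-c\,\nu(E). \]
Then
\[ \mu^*(K_{F_0}+c\Delta_{F_0})=K_{F_1}+c\Delta_{F_1}+R,\qquad R\ge0. \]
So $F_1$ satisfies \eqref{eqn.terminal}, and it is a $c$-model with boundary
$c\Delta_{F_1}+R+\mu^*B'_0$.

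The divisor $-(K_{F_1}+c\Delta_{F_1})$ is big.
Hence a minimal model program with scaling for $K_{F_1}+c\Delta_{F_1}$ ends
with a Mori fiber space $F\to G$, and $F$ is a $c$-model.
Along the program, log discrepancies do not decrease.
Those of contracted divisors strictly increase from the value $1-c\,\nu(E)$.
This gives \eqref{eqn.terminal}.
\end{proof}

\subsection{Construction II: Two adjoint divisors}
\label{ss.constrII}
Let $F\to G$ be as in Proposition \ref{prop.mori}, let $L_1=L_0(G)$, and let
$P$ be the generic fiber, a variety over $L_1$.
It is $\Q$-factorial of Picard rank one, and $-(K_P+c\Delta_P)$ is ample.
We embed $P$ in $\PP^N_{L_1}$ by a multiple of this divisor, and choose a model
$T$ of $L_1/k$.

Let $Y$ be a smooth model of $L/k$ on which the rational maps to $S$, $T$ and
$\PP^N_k$ are morphisms, and on which the preimage of $S\smallsetminus U$ lies
in a simple normal crossing divisor.
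By Proposition \ref{prop.split}(i), $\Delta_Y$ has simple normal crossings and
does not dominate $S$.
We put
\[ \Lambda=K_Y+c\Delta_Y. \]

An ample $\R$-divisor $A$ on $Y$ is called \emph{critical} if $\Lambda+A$ is
pseudo-effective but not big.
In that case we write
\[ L(A)\subsetneq L \]
for the function field of the ample model of $\Lambda+A$.

\begin{prop}
\label{prop.ends}
The divisor $\Lambda$ is not pseudo-effective, and there is a critical
$\Q$-divisor $A_1$ with $L(A_1)=L_1$.
If $L\ne K$, there is also a critical $\Q$-divisor $A_0$ with
$K\subset L(A_0)$.
\end{prop}

\begin{proof}
We begin with a general remark.
Let $p\colon Y\to R$ be a contraction and $A$ an ample $\Q$-divisor on $Y$.
Suppose that $\Lambda+A$ is pseudo-effective but not big on the generic fiber
of $p$.
Then it has a good minimal model over $R$, on which it is the pullback of a
relatively ample divisor on the relative ample model $Z\to R$.
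Adding the pullback of a sufficiently ample divisor $H_R$ makes that divisor
ample.
Hence $A+p^*H_R$ is critical, and
\[ L(A+p^*H_R)=k(Z)\supset k(R). \]

Let $\mu\colon Y_\eta\to P$ be the birational morphism from the generic fiber
of $Y\to T$.
By \eqref{eqn.terminal},
\[ \Lambda|_{Y_\eta}=\mu^*(K_P+c\Delta_P)+\sum a_EE,\qquad a_E>0, \]
where the sum runs over all $\mu$-exceptional divisors.
In particular $\Lambda$ is not pseudo-effective.

The morphism to $\PP^N_k$ gives a nef $\Q$-divisor $H$ on $Y$ with
\[ H|_{Y_\eta}\sim_\Q-\mu^*(K_P+c\Delta_P). \]
Let $A$ be an ample divisor on $Y$.
Since $P$ is a $\Q$-factorial log Fano variety of Picard rank one, we may write
\[ A|_{Y_\eta}\sim_\Q bH|_{Y_\eta}+\sum b_EE. \]
For small rational $s>0$, the divisor $A'=(1-sb)H+sA$ is ample, and
\[ (\Lambda+A')|_{Y_\eta}\sim_\Q\sum(a_E+sb_E)E \]
is effective and $\mu$-exceptional.
So the ample model of $\Lambda+A'$ over $T$ is birational to $T$.
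The remark now produces $A_1$.

If $L\ne K$, the generic fiber of $Y\to S$ is geometrically rationally
connected of positive dimension.
On it, $\Lambda$ restricts to the canonical class, which is not
pseudo-effective.
Let $\lambda>0$ be the least number such that $\Lambda+\lambda A$ is
pseudo-effective on this fiber.
It is rational by (M3).
The remark, applied to $Y\to S$ and $\lambda A$, produces $A_0$.
\end{proof}

\subsection{Construction III: A path}
\label{ss.constrIII}
We keep this notation, and consider the following condition on $L$ and $c$.
\begin{itemize}
\item[$(*)$] Let $k\subset M_0\subset L$, let $F'$ be a $c$-model of $L/M_0$,
and let $F'\to G'$ be a contraction with $\dim G'<\dim F'$.
If $K\subset M_0(G')$, then $K\subset M_0$.
\end{itemize}

\begin{prop}
\label{prop.path}
Assume $(*)$, and let $A_0$ and $A_1$ be critical $\Q$-divisors.
If $K\subset L(A_0)$, then $K\subset L(A_1)$.
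\end{prop}

\begin{proof}
Since $\Lambda$ is not pseudo-effective, each ray of ample divisors contains
exactly one critical divisor, and it varies continuously with the ray.
The rays through $(1-s)A_0+sA_1$ therefore give a path of critical divisors
$A_s$, for $0\le s\le1$.

For small rational $\eta>0$, the divisors $H_0=A_0-\eta A_1$ and
$H_1=A_1-\eta A_0$ are ample.
Let $A_*$ be a sufficiently small positive rational multiple of $A_0+A_1$.
By compactness there is an integer $C$ such that the path lies in
\[ A_*+[0,C]H_0+[0,C]H_1. \]
We represent $A_*$, $H_0$ and $H_1$ by general effective $\Q$-divisors with
very small coefficients.
Then the boundaries
\[ \Theta=c\Delta_Y+A_*+a_0H_0+a_1H_1,\qquad 0\le a_0,a_1\le C, \]
have simple normal crossing support and coefficients at most $1/2$.
In particular they are $c$-lc.
We apply (M3) to this polytope.
Call $\Theta$ \emph{good} if $K_Y+\Theta$ is pseudo-effective and the function
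field of its ample model contains $K$.

Let $\mathcal{P}$ be a closed face of some $\mathcal{W}_i$ whose relative
interior meets the path.
We claim that either every point of $\mathcal{P}$ is good, or none is.

On $Y_i$ the divisors given by the points of $\mathcal{P}$ are semiample.
A curve of degree zero for one interior point has degree zero for all points of
$\mathcal{P}$.
So all interior points define the same contraction $Y_i\to Z$, and the
contraction defined by any $\Theta\in\mathcal{P}$ factors as
\[ Y_i\to Z\to R. \]
We have $\dim Z<\dim Y$, because the divisors $\Lambda+A_s$ are not big.

Suppose that some point of $\mathcal{P}$ is good.
The factorization shows that $K\subset k(Z)$.
Now let $\Theta\in\mathcal{P}$ be arbitrary.
Its contraction $Y_i\to R$ depends only on the smallest face containing
$\Theta$, so we may take $\Theta$ rational.
Consider the generic fiber of $Y_i\to R$, with the boundary induced by
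$\Theta$.
This pair is $c$-lc, and its log canonical divisor is $\Q$-linearly trivial.
Its boundary is $c$ times the non-split divisor, plus the effective big divisor
induced by $\Theta-c\Delta_Y$.
So it is a $c$-model of $L/k(R)$.
It contracts onto the generic fiber of $Z\to R$, whose function field $k(Z)$
contains $K$.
By $(*)$ we get $K\subset k(R)$.
This proves the claim.

The path is connected and is covered by finitely many closed faces
$\mathcal{P}$ as above.
Its initial point is good, so its endpoint is good as well.
\end{proof}

\section{Proof of the main theorem}
\label{sec.proof}
With $c'$ as in Proposition \ref{prop.descent}, we define positive rational
numbers by
\[ \gamma(0,c)=c,\qquad
\gamma(j,c)=\min\big(c,\ \gamma(j-1,c'(j,c))\big). \]
Let $\pi\colon X\to S$ and $\Delta$ be as in Theorem \ref{thm.general}.

\begin{prop}
\label{prop.induction}
Assume that $K_S+\gamma(j,c)\Delta$ is pseudo-effective.
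Let $K\subset L\subset k(X)$, with $L$ of transcendence degree at most $j$
over $k$.
If $L/L_0$ has a $c$-model, then $K\subset L_0$.
\end{prop}

\begin{proof}
We use induction on $j$, for all $c$ at once.
We may assume that $L\ne L_0$, so $j\ge1$.

We first check that $L$ and $c$ satisfy $(*)$.
Let $F'\to G'$ be as in that condition, with $K\subset M_1=M_0(G')$.
There is nothing to prove if $\dim G'=0$.
Otherwise $M_1/M_0$ has a $c'(j,c)$-model, by Proposition \ref{prop.descent}.
The transcendence degree of $M_1$ over $k$ is at most $j-1$, and the divisor
$K_S+\gamma(j-1,c'(j,c))\Delta$ is pseudo-effective.
The induction hypothesis gives $K\subset M_0$.

Now take $F\to G$ as in Proposition \ref{prop.mori}, and $L_1$, $Y$ and
$\Lambda$ as in Section \ref{ss.constrII}.

Suppose that $L=K$, so that $p\colon Y\to S$ is birational.
By Proposition \ref{prop.split}(iii), $\Delta_Y$ contains the strict transform
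of $\Delta$.
The pair $(S,\Delta)$ is log canonical, $S$ is smooth, and $c\le1/2$.
Hence every exceptional divisor $E$ over $S$ satisfies
\[ a(E,S,c\Delta)\ge\tfrac12\,a(E,S,0)+\tfrac12\,a(E,S,\Delta)\ge1. \]
It follows that $\Lambda-p^*(K_S+c\Delta)$ is effective.
Since $c\ge\gamma(j,c)$, the divisor $\Lambda$ is pseudo-effective.
This contradicts Proposition \ref{prop.ends}.

So $L\ne K$, and Proposition \ref{prop.ends} gives critical divisors with
$K\subset L(A_0)$ and $L(A_1)=L_1$.
By Proposition \ref{prop.path}, $K\subset L_1$.
Applying $(*)$ to $F\to G$, we obtain $K\subset L_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.general}]
Put $\gamma(n)=\gamma(n,1/2)$, $L=k(X)$ and $L_0=k(T)$.
Let $F$ be a Fano model of $L/L_0$ with canonical singularities.
By Proposition \ref{prop.split}(i), $\Delta_F=0$.
A general effective $\Q$-divisor equivalent to $-K_F$ makes $F$ a $1/2$-model.
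Proposition \ref{prop.induction} gives $k(S)\subset k(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Choose an integer $q\ge 1/\gamma(m+3)$.
Let $C$ be the generic fiber of $X\to S$, a conic over $K=k(S)$.
We may assume that $X$ is smooth and projective.

Let $Z$ be a smooth projective, geometrically rationally connected variety of
dimension at most $m$.
Along each component of $\Delta$, the class of $C$ has a nonzero residue in
$H^1(\kappa,\Z/2\Z)$, where $\kappa$ is the function field of the component.
This residue remains nonzero in any regular extension of valued fields.
Hence neither $C$ nor $C\times Z$ has a point over such an extension.
By Proposition \ref{prop.split}(iii), the fibers of $X\times Z\to S$ over the
generic points of $\Delta$ are not split.
So Theorem \ref{thm.general} applies to $X\times Z\to S$.

(i) Suppose that $X\times Z$ is rational.
Then a smooth projective model of $Z$ is geometrically rationally connected.
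Theorem \ref{thm.general}, with $T$ a point, gives $K\subset k$, which is
absurd.

(ii) We identify the function fields of $X\times\PP^m$ and $X'\times\PP^m$,
and call this field $L$.
Theorem \ref{thm.general}, with $T=X'$, gives $K\subset k(X')$.
So $k(X')=K(C')$ for a smooth projective curve $C'$ over $K$.
It is dominated by $C\times\PP^m$, and is therefore a conic.
Both $C$ and $C'$ have points over $L$, which is purely transcendental over
each of $K(C)$ and $K(C')$.
By specialization, each conic has a point over the function field of the other.
By Witt's theorem \cite{witt}, the kernel of the map from the Brauer group of
$K$ to that of the function field of a conic is generated by the class of the
conic.
So $C$ and $C'$ have the same class, and are isomorphic.
Hence $X'$ is birational to $X$.

(iii) Let $\sigma$ be a $k$-automorphism of $L=k(X\times\PP^m)$.
The extension $L/K$ has the smooth Fano model $C\times\PP^m$.
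So $L/\sigma(K)$ also has a smooth Fano model, and Theorem \ref{thm.general}
gives $K\subset\sigma(K)$.
The same holds for $\sigma^{-1}$.
Therefore $\sigma(K)=K$.
\end{proof}

\begin{thebibliography}{19}

\bibitem{AM} M. Artin and D. Mumford,
\emph{Some elementary examples of unirational varieties which are not rational},
Proc. London Math. Soc. (3) 25 (1972), 75--95.

\bibitem{BCSS} A. Beauville, J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and
P. Swinnerton-Dyer,
\emph{Vari\'et\'es stablement rationnelles non rationnelles},
Ann. of Math. (2) 121 (1985), 283--318.

\bibitem{birkarfib} C. Birkar,
\emph{Log Calabi--Yau fibrations},
arXiv:1811.10709.

\bibitem{BAB} C. Birkar,
\emph{Singularities of linear systems and boundedness of Fano varieties},
Ann. of Math. (2) 193 (2021), 347--405.

\bibitem{birkarsing} C. Birkar,
\emph{Singularities on Fano fibrations and beyond},
arXiv:2305.18770.

\bibitem{BCHM} C. Birkar, P. Cascini, C. D. Hacon, and J. McKernan,
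\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem{BLZ} J. Blanc, S. Lamy, and S. Zimmermann,
\emph{Quotients of higher-dimensional Cremona groups},
Acta Math. 226 (2021), 211--318.

\bibitem{CKPZ} L. F. Cavenaghi, L. Katzarkov, D. Pomerleano, and Z. Zhang,
\emph{An atomic approach to Shokurov's conic-bundle conjecture},
arXiv:2610.41174.

\bibitem{bMMP} D. Chan et al.,
\emph{The minimal model program for b-log canonical divisors and applications},
arXiv:1707.00834.

\bibitem{EGFS} P. Engel, O. de Gaay Fortman, and S. Schreieder,
\emph{Matroids and the integral Hodge conjecture for abelian varieties},
arXiv:2507.15704.

\bibitem{GX} T. Gong and S. Xu,
\emph{Irrationality of the first stabilization of a complex smooth cubic
threefold},
arXiv:2609.21642.

\bibitem{HM} C. D. Hacon and J. McKernan,
\emph{The Sarkisov program},
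J. Algebraic Geom. 22 (2013), 389--405.

\bibitem{HKT} B. Hassett, A. Kresch, and Yu. Tschinkel,
\emph{Stable rationality and conic bundles},
Math. Ann. 365 (2016), 1201--1217.

\bibitem{LM} S. Lyu and T. Murayama,
\emph{The relative minimal model program for excellent algebraic spaces and
analytic spaces in equal characteristic zero},
arXiv:2209.08732.

\bibitem{sarkisov} V. G. Sarkisov,
\emph{On conic bundle structures},
Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 371--408.

\bibitem{SB} N. I. Shepherd-Barron,
\emph{Stably rational irrational varieties},
in The Fano Conference, Univ. Torino, Turin, 2004, pp. 693--700.

\bibitem{skorobogatov} A. N. Skorobogatov,
\emph{Descent on fibrations over the projective line},
Amer. J. Math. 118 (1996), 905--923.

\bibitem{TZ} Yu. Tschinkel and Z. Zhang,
\emph{Universal torsors over quartic del Pezzo surfaces and stable
rationality},
arXiv:2608.20029.

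\bibitem{witt} E. Witt,
\emph{\"Uber ein Gegenbeispiel zum Normensatz},
Math. Z. 39 (1935), 462--467.

\end{thebibliography}
\end{document}
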